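\documentclass[12pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Bb}{{\bf B}}
\newcommand{\Ag}{{\cal A}}
\newcommand{\Dg}{{\cal D}}
\newcommand{\Eg}{{\cal E}}
\newcommand{\Fg}{{\cal F}}
\newcommand{\Ig}{{\cal I}}
\newcommand{\Pg}{{\cal P}}
\newcommand{\Sg}{{\cal S}}
\newcommand{\Tg}{{\cal T}}
\newcommand{\Ug}{{\cal U}}
\newcommand{\Vg}{{\cal V}}
\newcommand{\Xg}{{\cal X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ax}{\langle x\rangle}
\newcommand{\ay}{\langle y\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\w}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
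\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{The $L^p$ boundedness of wave operators for Schr\"odinger operators
with scaling critical potentials and threshold singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\section{Introduction}

Let $m\geq 3$ and let $V\in L^{m/2}(\R^m)$ be real valued. We study the operator
$H=-\Delta+V$, defined as a form sum in $L^2(\R^m)$, and compare it with
$H_0=-\Delta$. By \cite{IS} and \cite{KT}, $H$ has neither positive eigenvalues nor
singular continuous spectrum, and the wave operators
\[
W_\pm=\mathop{\mbox{s-lim}}_{t\to\pm\infty}e^{itH}e^{-itH_0}
\]
exist and map $L^2$ onto the absolutely continuous subspace of $H$. If $P_{\rm ac}$
is the projection onto that subspace, then
\begin{equation}\label{inter}
F(H)P_{\rm ac}=W_\pm F(H_0)W_\pm^\ast
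\end{equation}
for Borel functions $F$. Thus $L^p$ bounds for $W_\pm$ carry estimates for $H_0$ over
to $H$. Finco and Yajima \cite{FY} proved such bounds in even dimensions $m\geq 6$,
for potentials which decay faster than $|x|^{-m-2}$ and satisfy a condition on the
Fourier transform. We replace these hypotheses by a single weaker one, which is
invariant under the scaling $V\mapsto a^2V(a\,\cdot)$, and for $m\geq5$ we find the
exact range of $p$.

Put $m_\ast=\frac{m-1}{m-2}$. For $g\in L^1$ vanishing outside a ball of radius $r$,
with any center, let
\begin{equation}\label{atom}
[g]_r=\min\Big\{r^{\frac12}\big\||\xi|^{\frac{m-3}2}\hat g\big\|_2,\
r^{\frac1{m_\ast}}\|\hat g\|_{m_\ast}\Big\}.
\end{equation}
This is unchanged when $g$ and $r$ are replaced by $a^2g(ax+x_0)$ and $r/a$. The
Sobolev and Hausdorff--Young inequalities give $\|g\|_{m/2}\leq C[g]_r$.

\begin{definition}
$\Vg\subset L^{m/2}$ is the Banach space of all sums $V=\sum_jg_j$ with
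$\sum_j[g_j]_{r_j}<\infty$. The norm $\|V\|_\Vg$ is the infimum of $\sum_j[g_j]_{r_j}$.
\end{definition}

Let $\Eg$ be the space of solutions $\phi\in L^{2m/(m-2)}$ of $-\Delta\phi+V\phi=0$.
We call $H$ {\it of generic type} if $\Eg=\{0\}$ and {\it of exceptional type} otherwise.
For $m\geq5$ we have $\Eg=\ker H$ (Lemma \ref{kernel}). We write $\Ig$ for the group of
isometries of $\R^m$, and $\Pg$ for the set consisting of the open half-spaces and
$\R^m$ itself. An operator $T$ on $L^2$ is called bounded in $L^p$ if
$\|Tf\|_p\leq C\|f\|_p$ for $f\in L^2\cap L^p$, and similarly for $W^{k,p}$.

\begin{theorem}\label{main}
Let $m\geq3$ and let $V\in\Vg$ be real valued.

\noindent{\rm (1)} If $H$ is of generic type, there are finite complex Borel measures
$\mu_\pm$ on $\Pg\times\Ig$ such that
\begin{equation}\label{structure}
W_\pm f(x)=\int_{\Pg\times\Ig}1_\Pi(x)f(\gamma x)\,d\mu_\pm(\Pi,\gamma).
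\end{equation}
In particular $W_\pm$ are bounded in $L^p$ for all $1\leq p\leq\infty$. If moreover
$\pa^\alpha V\in\Vg$ for $|\alpha|\leq\ell$, they are bounded in $W^{k,p}$ for
$0\leq k\leq\ell$ and $1\leq p\leq\infty$.

\noindent{\rm (2)} Let $m\geq5$, let $H$ be of either type, and let $1\leq p\leq\infty$,
$\frac1p+\frac1{p'}=1$. Then
\[
W_\pm\ \mbox{are bounded in}\ L^p\quad\Longleftrightarrow\quad\ker H\subset L^{p'}.
\]
The condition on the right always holds when $1\leq p<m/2$.

\noindent{\rm (3)} If $1<p<\infty$, $W_\pm$ are bounded in $L^p$, and
$\pa^\alpha V\in L^\infty$ for $|\alpha|\leq\ell$, then $W_\pm$ are bounded in $W^{k,p}$
for $0\leq k\leq\ell+2$.
\end{theorem}

We comment on the hypothesis and on earlier work.

\begin{remark}\label{examples}
A smooth dyadic partition of unity in $x$ shows that each of the following
conditions, with some $\ep>0$, implies $V\in\Vg$:
\begin{align}
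&|\pa^\alpha V(x)|\leq C\ax^{-2-|\alpha|}\big(\log(2+|x|)\big)^{-1-\ep}
\quad\mbox{for }|\alpha|\leq\tfrac{m-2}2, \label{ex1}\\
&\ax^{\frac12+\ep}V\in H^{\frac{m-3}2}(\R^m), \label{ex2}\\
&\Fg\big(\ax^{\frac1{m_\ast}+\ep}V\big)\in L^{m_\ast}(\R^m). \label{ex3}
\end{align}
For the last one, note that the dyadic piece of $\ax^{-s}$ at $|x|\sim2^j$ has a
Fourier transform of $L^1$ norm $O(2^{-js})$. When $m=3$, $\Vg$ contains the space
$\dot B^{1/2}$ defined by
$\sum_{j\in{\bf Z}}2^{j/2}\|V\|_{L^2(2^j<|x|<2^{j+1})}<\infty$, and hence every $V$ with
$|V(x)|\leq C\ax^{-2-\ep}$.
\end{remark}

\begin{remark}\label{sharp}
Both the decay and the order of smoothness are optimal. Part (1) is false under
\eqref{ex1} with $\ep=0$, as we show at the end of Section 7. For $m\geq4$ and every
$\alpha<\frac{m-3}2$, Erdo\u gan, Goldberg and Green \cite{EGG}, building on \cite{GV},
found compactly supported $V\in C^\alpha$ for which $W_\pm$ are unbounded in $L^\infty$
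because of their behavior at high energy. Condition \eqref{ex2} reaches the endpoint
$\frac{m-3}2$.
\end{remark}

\begin{remark}
The $L^p$ theory of wave operators is due to Yajima \cite{Y1}. For $H$ of generic type,
\cite{FY} and its odd dimensional companion \cite{Y2} assume
\begin{equation}\label{old}
|V(x)|\leq C\ax^{-m-2-\ep}\quad\mbox{and}\quad
\Fg\big(\ax^{\frac2{m_\ast}+\ep}V\big)\in L^{m_\ast}.
\end{equation}
These are still the hypotheses used for the high energy part in \cite{CMY}. By
\eqref{ex3}, the first of them can be dropped and the weight in the second can be halved.

For $m=3$, a structure formula for $V\in\dot B^{1/2}$ was stated by Beceanu \cite{B}. The
later work of Beceanu and Schlag obtains such a formula for $\ax^{1+\ep}V\in L^2$
\cite{BS1}, and for potentials which are small in a different invariant norm \cite{BS2}.
The survey \cite{S} records the scaling invariant case for large potentials as open.
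Their formula has one reflection in each term, whereas \eqref{structure} allows all
isometries.
\end{remark}

\begin{remark}
For $H$ of exceptional type, \cite{FY} gives the range $\frac m{m-2}<p<\frac m2$ when
$V$ decays faster than $|x|^{-m-3}$ (or $|x|^{-10}$ if $m=6$). Goldberg and Green
\cite{GG} and Yajima \cite{Y3} enlarged the range and related it to the moments of
$V\phi$, $\phi\in\ker H$. Cheng, Miao and Yao \cite{CMY} recently completed the
classification, including $p=\infty$, under \eqref{old} and
$|V(x)|\leq C\ax^{-m-4-\ep}$. They also trace the obstruction to a finite rank operator
built from $\ker H$. Part (2) needs no decay beyond $V\in\Vg$.

To compare the statements, suppose also that $|V(x)|\leq C\ax^{-5-\ep}$. The multipole
expansion of $\phi=\Delta^{-1}V\phi$ reads
$\phi=\sum_{l=0}^2|x|^{2-m-l}Y_l(x/|x|)+O(|x|^{-m-1})$, where $Y_l=0$ exactly when $V\phi$
annihilates the homogeneous harmonic polynomials of degree $l$. Part (2) then gives
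the four ranges $[1,\frac m2)$, $[1,m)$, $[1,\infty)$, $[1,\infty]$ of \cite{CMY}. We do not
treat the exceptional case for $m=3,4$, where resonances occur.
\end{remark}

By \eqref{inter}, whenever $2\leq p\leq\infty$ and $W_\pm$ are bounded in $L^p$,
\[
\|e^{-itH}P_{\rm ac}f\|_p\leq C|t|^{-m(\frac12-\frac1p)}\|f\|_{p'}.
\]
In particular the $L^1$-$L^\infty$ estimate holds in the generic case, in every
dimension $m\geq3$, for potentials with $\frac{m-3}2$ derivatives in the sense of
\eqref{ex2}. Erdo\u gan and Green \cite{EG} reached this order of smoothness for
$m=5,7$.

Since $W_+f=\overline{W_-\bar f}$, we consider only $W=W_-$. The proof starts from
Yajima's formula \cite{Y1} for the first Born term. As emphasized in \cite{B} and
\cite{BS1}, it turns a plane wave into an average of reflected plane waves, each cut
off to a half-space. Our main observation is that a reflected wave is again a plane
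wave of the same energy. The same formula can therefore be applied once more, with $V$
replaced by $1_\Pi V$. The cut-off costs nothing, because the first Born term is
controlled by derivatives parallel to $\pa\Pi$ alone. So the operator
$(H_0-\lam^2-i0)^{-1}V$ acts boundedly on the operators of the form \eqref{structure}.

The paper is arranged as follows. Section 2 establishes this fact, which settles the
case of small $V$, and estimates some model operators at the threshold. In Section 3 we
write $V$ as a small potential plus a test function, and study the resulting Fredholm
operator by Wiener's lemma. The use of that lemma for large potentials follows
\cite{BG}, \cite{B} and \cite{BS1}. Sections 4 and 5 treat low energies in the generic
and the exceptional case, Section 6 treats high energies, and Section 7 concludes.

We write $\ax=(1+|x|^2)^{1/2}$, $\Sigma=S^{m-1}$, $\la u,v\ra=\int\bar uv\,dx$ and
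$(u\otimes v)f=u\la v,f\ra$. The Fourier transform $\hat f=\Fg f$ is unitary, $b(D)$ is the
Fourier multiplier with symbol $b$, and $\Dg=\Fg^{-1}C_0^\infty(\R^m\setminus\{0\})$. We
put $e_\xi(x)=e^{ix\cdot\xi}$, $\gamma^\ast f=f\circ\gamma$ and $\tau_yf=f(\cdot+y)$. The bounded
operators on a Banach space $\Xg$ form $\Bb(\Xg)$. For a function $F(\xi)=F(x,\xi)$ we set
\[
\Op(F)f=(2\pi)^{-m/2}\int F(\xi)\hat f(\xi)\,d\xi,\qquad f\in\Dg,
\]
and use the same symbol for the extension to $L^2$ when there is one.

\section{Preliminaries}

\subsection{Resolvents}

Let $Y=L^{2m/(m-2)}$ and $Y'=L^{2m/(m+2)}$, so that $V$ maps $Y$ to $Y'$ with norm at
most $\|V\|_{m/2}$. Let $G_0(\lam)=(H_0-\lam^2)^{-1}$ for $\Im\lam>0$, extended to real
$\lam$ by its boundary values. Besides the facts recalled in the introduction, we use
two known results.
\begin{enumerate}
\item[(R1)] $G_0(\lam)\colon Y'\to Y$ is bounded uniformly in $\Im\lam\geq0$
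(\cite{KRS}).
\item[(R2)] For real $V\in L^{m/2}$, $(H-\lam^2-i\ep)^{-1}\colon Y'\to Y$ is bounded uniformly
for $0<\ep\leq1$ and $\lam$ in a compact subset of $(0,\infty)$ (\cite[Theorem 1.3]{IS},
together with the absence of positive eigenvalues \cite{KT}).
\end{enumerate}
The convolution kernel of $G_0(\lam)$ is continuous in $\lam$. Locally uniformly in $\lam$,
it is bounded by a multiple of $|x|^{2-m}+|x|^{-(m-1)/2}\in L^1+Y$. By (R1) and the density of
$C_0^\infty$, it follows that $G_0(\lam)\colon Y'\to Y$ is strongly continuous and that
$G_0(\lam)V\in\Bb(Y)$ is norm continuous on $\Im\lam\geq0$. Since
$(1+(H_0-z)^{-1}V)^{-1}=1-(H-z)^{-1}V$, (R2) shows that $1+G_0(\lam)V$ is invertible in
$Y$ for every $\lam>0$.

For $f\in\Dg$ define
\[
E(\lam)f=(2\pi)^{-m/2}\lam^{m-1}\int_\Sigma e_{\lam\w}\hat f(\lam\w)\,d\w .
\]
This is $O(\ax^{-(m-1)/2})$ by stationary phase. It is a continuous $Y$-valued function
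of $\lam$ with compact support in $(0,\infty)$, and its integral over $\lam$ is $f$. The
operator $E(\lam)$ commutes with $\gamma^\ast$ for all $\gamma\in\Ig$. We have the stationary
formula
\begin{equation}\label{stat}
Wf=\int_0^\infty(1+G_0(\lam)V)^{-1}E(\lam)f\,d\lam,\qquad f\in\Dg.
\end{equation}
Indeed, for $v\in C_0^\infty$, taking the limit which defines $W$ in the Abel sense gives
\begin{align*}
\la v,Wf-f\ra&=-\lim_{\ep\downarrow0}\,i\int_{-\infty}^0e^{\ep t}
\la e^{-itH}v,Ve^{-itH_0}f\ra\,dt\\
&=-\lim_{\ep\downarrow0}\int_0^\infty\la v,(H-\lam^2-i\ep)^{-1}VE(\lam)f\ra\,d\lam,
\end{align*}
and (R2) allows us to pass to the limit under the integral.

\subsection{Born terms}

Let $X$ be the space with norm $\|g\|_X=\|\hat g\|_{m_\ast}$; it is contained in
$L^{m-1}$. For a closed ball $B$, let $X_B\subset L^1\cap L^{m-1}\subset Y'$ consist of the
elements of $X$ supported in $B$. Isometries, convolutions with $L^1$ functions and
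multiplications by test functions are bounded in $X$. By M.~Riesz's theorem, the
multiplications by $1_\Pi$, $\Pi\in\Pg$, are uniformly bounded in $\Fg^{-1}L^q$ for each
$1<q<\infty$, and in particular in $X$.

\begin{definition}
$\Ug$ is the space of operators $U=\int1_\Pi\gamma^\ast\,d\mu(\Pi,\gamma)$ on $L^2$, where
$\mu$ is a finite complex Borel measure on $\Pg\times\Ig$. The norm $\|U\|_\Ug$ is the
infimum of $\|\mu\|$ over the measures which represent $U$.
\end{definition}

As a quotient of a space of measures by a closed subspace, $\Ug$ is a Banach space. It
contains the identity $1$. The defining formula extends $U$ and $U^\ast$ to $L^p$,
$1\leq p\leq\infty$, and to $X$, with norms at most $C\|U\|_\Ug$. If $s\mapsto T_s\in\Ug$ is
Bochner integrable with respect to a measure $\nu$ and $s\mapsto\gamma_s\in\Ig$ is
measurable, then the strong integral $\int T_s\gamma_s^\ast\,d\nu(s)$ belongs to $\Ug$, and
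\begin{equation}\label{average}
\Big\|\int T_s\gamma_s^\ast\,d\nu(s)\Big\|_\Ug\leq\int\|T_s\|_\Ug\,d|\nu|(s).
\end{equation}
This is clear for simple functions $T_s$ and follows in general by density. In
particular $U\mapsto Ub(D)$ is bounded in $\Ug$ when $\hat b\in L^1$.

For $g\in L^1$ and $\w\in\Sigma$ define a distribution in $t\in\R$ by
\[
L[g](t,\w)=i(2\pi)^{-m/2}\int_0^\infty e^{irt}r^{m-2}\hat g(r\w)\,dr .
\]

\begin{lemma}\label{cut}
If $g$ vanishes outside a ball of radius $r$, then for every $\Pi\in\Pg$
\[
\|L[1_\Pi g]\|_{L^1(\R\times\Sigma)}\leq C[g]_r .
\]
\end{lemma}

\begin{proof}
The $L^1$ norm of $L[g]$ is invariant under $g\mapsto a^2g(ax+x_0)$, so we may assume that the
ball is $\{|x|\leq1\}$. Let $h=1_\Pi g$. For $|t|>2$ we have
\[
L[h](t,\w)=c_m\int h(x)(t-x\cdot\w)^{1-m}\,dx .
\]
Since $m\geq3$, this region contributes at most $C\|g\|_1\leq C[g]_1$. Let $I$ be the
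integral of $|L[h]|$ over $[-2,2]\times\Sigma$.

The exponent dual to $m_\ast$ is $m-1$, and $(m-2)m_\ast=m-1$. The inequalities of H\"older
and Hausdorff--Young therefore give
\[
I\leq C\int_\Sigma\Big(\int_0^\infty|\hat h(r\w)|^{m_\ast}r^{m-1}dr\Big)^{\frac1{m_\ast}}d\w
\leq C\|h\|_X\leq C\|g\|_X .
\]

For the other bound, let $\xi'$ be the component of $\xi$ parallel to $\pa\Pi$ (to any
fixed hyperplane if $\Pi=\R^m$). By Plancherel's theorem in $t$ and the Schwarz
inequality,
\begin{align*}
I&\leq C\int_\Sigma\Big(\int_0^\infty r^{2m-4}|\hat h(r\w)|^2dr\Big)^{\frac12}d\w\\
&\leq C\Big(\int_\Sigma|\w'|^{3-m}d\w\Big)^{\frac12}
\Big(\int_{\R^m}|\xi'|^{m-3}|\hat h(\xi)|^2d\xi\Big)^{\frac12}.
\end{align*}
The first integral in the last line is a multiple of $\int_0^\pi\sin\theta\,d\theta$. Since
$1_\Pi$ depends only on the normal variable, it commutes with $|D'|^{(m-3)/2}$. Hence the
second integral is at most $\||\xi'|^{(m-3)/2}\hat g\|_2^2\leq\||\xi|^{(m-3)/2}\hat g\|_2^2$.
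\end{proof}

Thus $\|L[g]\|_1\leq C_B\|g\|_X$ on $X_B$. By a partition of unity, $\|L[g]\|_1$ is also
bounded by a seminorm of $g$ in the Schwartz space $\Sg$. Let
$\Pi_{t,\w}=\{x:x\cdot\w>t\}$, and let $\sigma_{t,\w}x=x-2(x\cdot\w-t)\w$ be the reflection in
its boundary. Define
\[
\Omega[g]=\int_\Sigma\int_\R L[g](t,\w)\,1_{\Pi_{t,\w}}\sigma_{t,\w}^\ast\,dt\,d\w\in\Ug,
\qquad\|\Omega[g]\|_\Ug\leq\|L[g]\|_1 .
\]
With $\rho=x\cdot\w-t$ this reads
\begin{equation}\label{omega}
\Omega[g]f(x)=\int_\Sigma\int_0^\infty L[g](x\cdot\w-\rho,\w)f(x-2\rho\w)\,d\rho\,d\w .
\end{equation}
The next lemma is the formula of \cite{Y1} at fixed energy.

\begin{lemma}\label{born}
Let $g\in X_B$ or $g\in\Sg$. Then $\Omega[g]$ is a limit in $\Ug$ of operators $\Omega[g_n]$
with $g_n\in\Dg$, and
\begin{equation}\label{reflect}
G_0(|\xi|)(ge_\xi)=\Omega[g]e_\xi,\qquad\xi\neq0 .
\end{equation}
\end{lemma}

\begin{proof}
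Let $g\in\Dg$ first. The left side of \eqref{reflect} is the limit as $\ep\downarrow0$ of
\[
(2\pi)^{-m/2}\int\frac{e^{ix\cdot(k+\xi)}\hat g(k)}{|k|^2+2k\cdot\xi-i\ep}\,dk .
\]
Put $k=r\w$ and insert
\[
\frac1{r^2+2r\w\cdot\xi-i\ep}=\frac ir\int_0^\infty e^{-i\rho(r+2\w\cdot\xi)-\ep\rho/r}\,d\rho .
\]
For fixed $x$, two integrations by parts show that the $r$-integral is
$O(\la\rho\ra^{-2})$ uniformly in $\ep$ and $\w$. Dominated convergence gives the right side
of \eqref{omega} with $f=e_\xi$.

In general let $g_n=(\Phi(D/n)-\Phi(nD))g\in\Dg$, where $\Phi\in C_0^\infty$ is radial and
equal to $1$ near $0$. Then $g_n\to g$ in $Y'$. The function $L[g_n]$ arises from $L[g]$ by
applying the corresponding one dimensional multiplier in $t$. For almost every $\w$,
$L[g](\cdot,\w)$ is integrable and has integral zero, because $r^{m-2}\hat g(r\w)$ vanishes at
$r=0$. Hence $L[g_n]\to L[g]$ in $L^1$, and both assertions follow.
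\end{proof}

We can now treat all Born terms at once.

\begin{proposition}\label{gamma}
There is a bounded linear map $V\mapsto\Gamma_V$ from $\Vg$ to $\Bb(\Ug)$ such that
\begin{equation}\label{defgamma}
(\Gamma_VU)E(\lam)f=G_0(\lam)V\,UE(\lam)f\qquad(U\in\Ug,\ f\in\Dg,\ \lam>0).
\end{equation}
\end{proposition}

\begin{proof}
Since $Tf=\int TE(\lam)f\,d\lam$ for $T\in\Ug$, the identity \eqref{defgamma} determines
$\Gamma_VU$ uniquely.

Let $V\in C_0^\infty$ be supported in a ball $B$ of radius $r$. The function
$\widehat{1_\Pi V}$ is continuous in $\Pi$ with values in $L^2$, and bounded in $L^q$ for every
$q>1$. Hence $\Pi\mapsto1_\Pi V\in X_B$ is continuous, and so is
$\Pi\mapsto\Omega[1_\Pi V]\in\Ug$. For $U=\int1_\Pi\gamma^\ast d\mu$ we set
\begin{equation}\label{gammaU}
\Gamma_VU=\int\Omega[1_\Pi V]\,\gamma^\ast\,d\mu(\Pi,\gamma).
\end{equation}
By \eqref{average} and Lemma \ref{cut}, its norm in $\Ug$ is at most $C[V]_r\|\mu\|$.
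Integrating \eqref{reflect} over the sphere $|\xi|=\lam$, and using
$\gamma^\ast E(\lam)=E(\lam)\gamma^\ast$, we obtain
\[
\Omega[1_\Pi V]\gamma^\ast E(\lam)f=G_0(\lam)V1_\Pi\gamma^\ast E(\lam)f .
\]
Integration in $\mu$ gives \eqref{defgamma}. So $\Gamma_VU$ does not depend on the choice of
$\mu$, and $\|\Gamma_V\|\leq C[V]_r$.

Any $g$ with $[g]_r<\infty$ is a telescoping sum of mollifications, whose terms have
$\sum[\,\cdot\,]_{2r}\leq C[g]_r$. Thus every $V\in\Vg$ is a sum $\sum g_j$ with
$g_j\in C_0^\infty$ and $\sum[g_j]_{r_j}\leq C\|V\|_\Vg$. Put $\Gamma_V=\sum\Gamma_{g_j}$. Since
$\sum g_j$ converges in $L^{m/2}$, (R1) gives \eqref{defgamma}. Uniqueness shows that
$\Gamma_V$ is well defined and linear in $V$.
\end{proof}

The proof also shows that $C_0^\infty$ is dense in $\Vg$. Testing on $E(\lam)f$, we see that
\begin{equation}\label{commute}
\Gamma_V\int T_s\gamma_s^\ast\,d\nu=\int(\Gamma_VT_s)\gamma_s^\ast\,d\nu
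\end{equation}
in the situation of \eqref{average}. For real $V$, \eqref{defgamma} shows that
$1+\Gamma_V$ is injective. Together with \eqref{stat} it also shows that, for a radial
$\Psi\in\C+C_0^\infty$ and $U\in\Ug$,
\begin{equation}\label{identify}
(1+\Gamma_V)U=\Psi(D)\quad\Longrightarrow\quad U=W\Psi(D).
\end{equation}
In particular $W=\sum_{n\geq0}(-\Gamma_V)^n1\in\Ug$ when $\|V\|_\Vg$ is small.

\subsection{The free resolvent in the Wiener algebra}

For a Banach space $\Xg$, let $\Ag(\Xg)$ be the space of functions
$\int e^{iy\cdot\xi}a(y)\,dy$ with $a\in L^1(\R^m,\Xg)$, normed by $\|a\|_{L^1}$, and let
$\Ag=\Ag(\C)$. We say that $F$ is {\it locally in} $\Ag(\Xg)$ on an open set $O$ if
$\Phi F\in\Ag(\Xg)$ for all $\Phi\in C_0^\infty(O)$. Smooth functions have this property, and
it is preserved by bounded bilinear products.

We recall Wiener's lemma. {\it If $F$ is locally in $\Ag(\Bb(\Xg))$ on $O$ and is invertible
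at each point of $O$, then $F^{-1}$ is locally in $\Ag(\Bb(\Xg))$ on $O$.} Indeed, by the
continuity of translation in $L^1$, the norm of
$\Phi((\xi-\xi_0)/\delta)(F(\xi)-F(\xi_0))$ tends to $0$ with $\delta$. A Neumann series then inverts
$F$ near $\xi_0$, and a partition of unity finishes the proof.

\begin{lemma}\label{source}
Let $h(\xi)=h(x,\xi)$ have compact support in $\xi$, and let either $h\in\Ag(X_B)$ or
$h\in\Sg(\R^{2m})$. Then there is $T\in\Ug$ with $Te_\xi=G_0(|\xi|)h(\xi)$ for $\xi\neq0$, so that
$T=\Op(G_0(|\xi|)h(\xi))$. In the second case $\|T\|_\Ug$ is bounded by a seminorm of $h$, for
a fixed support in $\xi$.
\end{lemma}

\begin{proof}
Multiplication by $e_{-\xi}$ is a smooth $\Bb(X_B)$-valued function of $\xi$, as one sees by
inserting a test function equal to $1$ on $B$. Hence
$e_{-\xi}h(\xi)=\int e^{iy\cdot\xi}g_y\,dy$, where $y\mapsto g_y$ is in $L^1(\R^m,X_B)$ in the first
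case, and $g_y(x)$ is in $\Sg(\R^{2m})$ in the second. By \eqref{average} and \eqref{reflect} we
may take $T=\int\Omega[g_y]\tau_y\,dy$.
\end{proof}

Given $R>0$, take a radial $\chi\in C_0^\infty$ with $\chi(k)=1$ for $|k|\leq2R$, and split
\[
G_0(\lam)=\chi(D)G_0(\lam)+(1-\chi(D))G_0(\lam)=G^\flat(\lam)+G^\sharp(\lam).
\]
For $|\lam|<2R$, $G^\sharp(\lam)$ is a multiplier of order $-2$, with kernel
$O(|x|^{2-m}\ax^{-N})$ for every $N$. This kernel is an analytic function of $\lam^2$ with
values in $L^1\cap L^{m_\ast}$. The kernel $G^\flat(\lam,x)$ of the first part is bounded and
continuous for $0\leq\lam\leq R$. For $\Phi\in C_0^\infty(\{|\xi|<R\})$ put
\begin{gather*}
F_0(x,\xi)=\Phi(\xi)G^\flat(|\xi|,x),\qquad F_1(x,\xi)=|\xi|^{-2}F_0(x,\xi),\\
F_2(x,\xi)=|\xi|^{-2}\Phi(\xi)\big(G^\flat(|\xi|,x)-G^\flat(0,x)\big).
\end{gather*}

\begin{lemma}\label{model}
{\rm (1)} $\Op(F_0)\in\Ug$.

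\noindent{\rm (2)} Let $m\geq5$. Then $\Op(F_1)$ is bounded in $L^p$ for $1\leq p<\frac m2$, and
$\Op(F_2)$ is bounded in $L^p$ for $\frac m{m-2}<p\leq\infty$. The function $F_2$ is bounded and
extends continuously to $\xi=0$, where it equals $\Phi(0)$ times the kernel of
$\chi(D)(-\Delta)^{-2}$.

\noindent{\rm (3)} We have $\sup_x\|F_0(x,\cdot)\|_\Ag<\infty$ and, if $m\geq5$,
$\sup_x\|F_2(x,\cdot)\|_\Ag<\infty$.
\end{lemma}

\begin{proof}
Write $P=(|k|^2-|\xi|^2-i0)^{-1}$. For an amplitude $a(k,\xi)$ let
\[
Z[a]=\Op\Big((2\pi)^{-m}\int e^{ik\cdot x}a(k,\xi)\,dk\Big).
\]
By Lemma \ref{source}, $Z[\theta P]$ is bounded in $\Ug$ when $\theta$ ranges over a bounded subset of
$C_0^\infty(\R^{2m})$. The choice $\theta=\Theta:=\chi(k)\Phi(\xi)$ proves (1).

For (2), let $\eta(k,\xi)$ be smooth away from the origin and homogeneous of degree $0$, with
$\eta=1$ for $|\xi|\leq|k|/4$ and $\eta=0$ for $|\xi|\geq|k|/2$. Then
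$b=\eta|k|^{-2}+(1-\eta)|\xi|^{-2}$ is smooth away from the origin, and
\begin{equation}\label{split}
\frac P{|\xi|^2}=bP+\frac\eta{|k|^2|\xi|^2},\qquad
\frac{P-|k|^{-2}}{|\xi|^2}=bP-\frac{1-\eta}{|k|^2|\xi|^2}.
\end{equation}
Multiplied by $\Theta$, these are the amplitudes of $\Op(F_1)$ and $\Op(F_2)$. Insert a partition
of unity $\sum_j\beta(2^jk,2^j\xi)$ with $\beta\in C_0^\infty(\R^{2m}\setminus\{0\})$. Only indices
$j\geq j_0$ occur. All terms in \eqref{split} are homogeneous of degree $-4$. Hence the $j$-th
piece of each of the resulting operators is
\[
2^{-(m-4)j}\delta_j^{-1}Z[a_j]\delta_j,\qquad\delta_jf=f(2^j\cdot).
\]
Here $a_j$ is $\theta_jP$ for the term $bP$, it is $\theta_j|\xi|^{-2}$ for the term with $\eta$, and it
is $\theta_j|k|^{-2}$ for the term with $1-\eta$. In each case $\{\theta_j\}$ is bounded in
$C_0^\infty(\R^{2m})$.

In the first case the $Z[a_j]$ are uniformly bounded in every $L^p$. In the second their
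kernels are $O(\ax^{-m-1}\ay^{2-m})$, so they are uniformly bounded in $L^p$ for
$p<\frac m2$. In the third their kernels are $O(\ax^{2-m}\ay^{-m-1})$, so they are uniformly
bounded in $L^p$ for $p>\frac m{m-2}$. Since $m>4$, we may sum over $j$.

The same decomposition writes $F_2$ as a series of continuous functions of size
$O(2^{-(m-4)j})$. At $\xi=0$ we have $\eta=1$ and $bP=|k|^{-4}$, which gives the value of
$F_2(x,0)$.

Finally, for $l=0,2$ the operator $\Op(F_l)$ has the continuous kernel
$(2\pi)^{-m}\int e^{-iy\cdot\xi}F_l(x,\xi)\,d\xi$. Its boundedness in $L^\infty$ says that this kernel
is integrable in $y$ uniformly in $x$, which is (3).
\end{proof}

\section{Threshold singularities}

From now on $V\in\Vg$ is real. We write $V=V_0+V_1$ with real $V_0\in C_0^\infty$, and with $V_1$
so small in $\Vg$ that $\|\Gamma_{V_1}\|\leq\frac12$ and $\|G_0(\lam)V_1\|_{\Bb(Y)}\leq\frac12$ for
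$\Im\lam\geq0$. Fix a ball $B\supset\supp V_0$.

The operator $H_1=H_0+V_1$ has no eigenvalues, since an eigenfunction with eigenvalue
$\lam^2\leq0$ would be annihilated by $1+G_0(\lam)V_1$. Its wave operator
$W_1=(1+\Gamma_{V_1})^{-1}1\in\Ug$ is therefore unitary in $L^2$, and it is an isomorphism of every
$L^p$ with inverse $W_1^\ast$. As operators from $Y'$ to $Y$,
\begin{equation}\label{G1}
G_1(\lam):=(1+G_0(\lam)V_1)^{-1}G_0(\lam)=W_1G_0(\lam)W_1^\ast .
\end{equation}
For $\Im\lam>0$ this is the intertwining property, and it extends to real $\lam$ by continuity.
Moreover
\begin{equation}\label{factor}
1+G_0(\lam)V=(1+G_0(\lam)V_1)(1+G_1(\lam)V_0).
\end{equation}
We study the operator
\[
M(\lam)=1+V_0G_1(\lam),\qquad\lam\geq0,
\]
in the space $X_B$.

\begin{lemma}\label{M}
{\rm (1)} For $U\in\Ug$, the function $\xi\mapsto V_0Ue_\xi$ is locally in $\Ag(X_B)$ on $\R^m$.

\noindent{\rm (2)} $M(\lam)-1$ is compact in $X_B$, and $M(|\xi|)$ is locally in $\Ag(\Bb(X_B))$ on
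$\R^m$.

\noindent{\rm (3)} If $m\geq5$, then $M(\lam)=M(0)+\lam^2M_2(\lam)$, where $M_2(|\xi|)$ is locally in
$\Ag(\Bb(X_B))$ on $\R^m$ and $M_2(0)=V_0W_1(-\Delta)^{-2}W_1^\ast$.
\end{lemma}

\begin{proof}
Let $\kappa\in\Sg$ and $\kappa_y=\kappa(\cdot-y)$. Uniformly in $\Pi$ and $\gamma$,
\[
\|V_01_\Pi\gamma^\ast\kappa_y\|_X+\|1_B1_\Pi\gamma^\ast\kappa_y\|_\infty
\leq C\la y-\gamma(0)\ra^{-m-1}.
\]
Therefore
\begin{equation}\label{ky}
\int\big(\|V_0U\kappa_y\|_X+\|1_BU\kappa_y\|_\infty\big)\,dy\leq C\|U\|_\Ug .
\end{equation}
Since $\int e^{iy\cdot\xi}\kappa_y\,dy=(2\pi)^{m/2}\hat\kappa(\xi)e_\xi$, this proves (1).

For (2) and (3) let $|\xi|<R$, and insert $G_0=G^\flat+G^\sharp$ into \eqref{G1}. The operators
$W_1$ and $W_1^\ast$ are bounded in $X$. So $V_0W_1G^\sharp(\lam)W_1^\ast$ is an analytic
$\Bb(X_B)$-valued function of $\lam^2$, and it has all the regularity claimed.

Choose a real and even $\kappa\in\Sg$ with $(2\pi)^{m/2}\hat\kappa=1$ on $\supp\chi$, and let
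$k_y=W_1\kappa_y$. Since $G^\flat(\lam,\cdot)=\kappa\ast G^\flat(\lam,\cdot)\ast\kappa$, we have
\begin{equation}\label{flat}
V_0W_1G^\flat(\lam)W_1^\ast=\iint G^\flat(\lam,y-z)\,(V_0k_y)\otimes k_z\,dy\,dz .
\end{equation}
By \eqref{ky} and the inclusion $X_B\subset L^1$, the function $(V_0k_y)\otimes k_z$ is Bochner
integrable over $\R^{2m}$ with values in $\Bb(X_B)$. Lemma \ref{model} (3) and Fubini's theorem now
give the assertions about the Wiener algebra, and Lemma \ref{model} (2) gives the value of
$M_2(0)$.

The operator \eqref{flat} is compact, being a Bochner integral of operators of rank one. If
$\chi$ is replaced by $\chi(\cdot/n)$, the kernel of $G^\sharp(\lam)$ has $L^1$ norm $O(n^{-2})$ by scaling.
Hence $M(\lam)-1$ is a norm limit of compact operators.
\end{proof}

\begin{lemma}\label{kernel}
$M(\lam)$ is invertible for $\lam>0$. The operator $G_1(0)$ maps $\ker M(0)$ bijectively onto
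$\Eg$, with inverse $\phi\mapsto-V_0\phi$, and $\la\phi,M(0)g\ra=0$ for all $\phi\in\Eg$ and $g\in X_B$.
Moreover $\Eg\subset L^q$ for $\frac m{m-2}<q\leq\infty$, and $\Eg=\ker H$ if $m\geq5$.
\end{lemma}

\begin{proof}
By Lemma \ref{M}, $M(\lam)$ is a Fredholm operator of index zero. Suppose $M(\lam)g=0$ and let
$\phi=G_1(\lam)g\in Y$. Then $g=-V_0\phi$, and $(1+G_0(\lam)V)\phi=0$ by \eqref{factor}. If $\lam>0$, this
forces $\phi=0$ and $g=0$.

Since $Y$ contains no nonzero harmonic function, $\Eg$ is the kernel of $1+G_0(0)V$ in $Y$.
Thus $G_1(0)$ maps $\ker M(0)$ injectively into $\Eg$. Conversely let $\phi\in\Eg$. Then
$\phi=-G_1(0)V_0\phi$, and the symmetry of $G_1(0)$ gives
\[
\la\phi,M(0)g\ra=\la\phi+G_1(0)V_0\phi,g\ra=0 .
\]
If the functional $\la\phi,\cdot\ra$ vanishes on $X_B$, then $V_0\phi=0$ and so $\phi=0$. Hence
$\dim\Eg$ is at most the codimension of the range of $M(0)$, which equals $\dim\ker M(0)$. This
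proves the bijectivity.

Every $\phi\in\Eg$ is thus of the form $W_1G_0(0)\psi$ with $\psi=W_1^\ast g\in L^1\cap L^{m-1}$. The
kernel $c|x|^{2-m}$ of $G_0(0)$ is in $L^1\cap L^{m_\ast}$ on $|x|<1$, and in $L^q$ on $|x|>1$ when
$q>\frac m{m-2}$. By Young's inequality $\phi\in L^q$ for these $q$.

If $m\geq5$ we may take $q=2$. Also $\nabla\phi\in L^2$, because $\phi=-G_0(0)V\phi$ and $V\phi\in Y'$.
So $\phi\in H^1$ and $H\phi=0$. The converse inclusion follows from $H^1\subset Y$.
\end{proof}

\subsection{Generic case}

The two lemmas above and Wiener's lemma give the following.

\begin{proposition}\label{geninv}
$M(|\xi|)^{-1}$ is locally in $\Ag(\Bb(X_B))$ on $\R^m\setminus\{0\}$. If $H$ is of generic type,
the same holds on $\R^m$.
\end{proposition}

\subsection{Exceptional case}

Let $m\geq5$, and let $\phi_1,\dots,\phi_d$ be a basis of $\Eg$ which is orthonormal in $L^2$. Put
\[
g_j=-V_0\phi_j,\qquad\psi_j=W_1^\ast g_j\in L^1\cap L^{m-1},\qquad
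\varphi_j=W_1^\ast\phi_j=G_0(0)\psi_j .
\]
The $g_j$ form a basis of $\ker M(0)$. The $\varphi_j$ are orthonormal and lie in $L^q$ for
$\frac m{m-2}<q\leq\infty$. Define the $d\times d$ matrix
$N(\lam)=\big(\la\phi_i,M_2(\lam)g_j\ra\big)$. By Lemma \ref{M} (3),
\[
N(0)_{ij}=-\la\psi_i,(-\Delta)^{-2}\psi_j\ra=-\la\varphi_i,\varphi_j\ra=-\delta_{ij}.
\]

\begin{proposition}\label{excinv}
On some ball $O$ centered at $0$, the entries of $N(|\xi|)$ and of $N(|\xi|)^{-1}$ are locally in
$\Ag$, and
\[
M(|\xi|)^{-1}=|\xi|^{-2}\sum_{i,j}\big(N(|\xi|)^{-1}\big)_{ij}\,g_i\otimes\phi_j+M_r(\xi),
\qquad\xi\neq0,
\]
with $M_r$ locally in $\Ag(\Bb(X_B))$ on $O$.
\end{proposition}

\begin{proof}
The first assertion follows from Wiener's lemma. Let $Q$ be a bounded projection of $X_B$ onto
$\ker M(0)$ and let $\overline Q=1-Q$. Write $Qg=\sum_j(\varrho g)_jg_j$ with $\varrho\colon X_B\to\C^d$, and
define $J\colon X_B\to\C^d$ by $(Jg)_i=\la\phi_i,g\ra$. Then $JM(0)=0$ by Lemma \ref{kernel}. Consider
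\[
K(\lam)=M(\lam)(\overline Q+\lam^{-2}Q)=M(\lam)\overline Q+M_2(\lam)Q .
\]
The last expression shows that $K(|\xi|)$ is locally in $\Ag(\Bb(X_B))$, and that
\begin{equation}\label{JK}
JK(\lam)=\lam^2JM_2(\lam)\overline Q+N(\lam)\varrho .
\end{equation}
The operator $K(0)=M(0)+M_2(0)Q$ is Fredholm of index zero. If $K(0)g=0$, then \eqref{JK} gives
$Qg=0$. Hence $M(0)g=0$, and so $g=Qg=0$. Thus $K(0)$ is invertible, and $K(|\xi|)^{-1}$ is locally
in $\Ag(\Bb(X_B))$ near $0$.

Now $M^{-1}=\overline QK^{-1}+\lam^{-2}QK^{-1}$, and \eqref{JK} yields
\[
\lam^{-2}\varrho K^{-1}=\lam^{-2}N^{-1}J-N^{-1}JM_2\overline QK^{-1}.
\]
The first term on the right produces the singular part. The remaining terms are locally in the
Wiener algebra.
\end{proof}

\section{Low energy estimate I, generic case}

\begin{proposition}\label{low1}
Let $\Phi\in C_0^\infty(\R^m)$ be radial. Suppose that $H$ is of generic type, or that
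$0\notin\supp\Phi$. Then $U\Phi(D)\in(1+\Gamma_V)\Ug$ for every $U\in\Ug$.
\end{proposition}

\begin{proof}
We begin with a formula which holds for every radial $\Phi\in C_0^\infty$ and for $H$ of either
type. If $w\in Y$ and $V_0w\in X_B$, one checks by multiplying out that
\[
(1+G_1(\lam)V_0)^{-1}w=w-G_1(\lam)M(\lam)^{-1}V_0w,\qquad\lam>0 .
\]
Let $U_1=(1+\Gamma_{V_1})^{-1}U$ and
\begin{equation}\label{u}
u(\xi)=\Phi(\xi)M(|\xi|)^{-1}V_0U_1e_\xi .
\end{equation}
For $f\in\Dg$ write $u_\lam=(2\pi)^{-m/2}\lam^{m-1}\int_\Sigma u(\lam\w)\hat f(\lam\w)\,d\w$. Taking
$w=U_1\Phi(D)E(\lam)f$ and using \eqref{factor}, we get
\begin{equation}\label{lowformula}
(1+G_0(\lam)V)^{-1}U\Phi(D)E(\lam)f=U_1\Phi(D)E(\lam)f-G_1(\lam)u_\lam .
\end{equation}

Next let $u$ be any compactly supported element of $\Ag(X_B)$. Lemma \ref{source} provides
$T\in\Ug$ with $TE(\lam)f=G_0(\lam)u_\lam$. By \eqref{defgamma}, the operator
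$T_u=(1+\Gamma_{V_1})^{-1}T\in\Ug$ satisfies
\begin{equation}\label{Tu}
T_uE(\lam)f=G_1(\lam)u_\lam,\qquad T_u=\Op\big(G_1(|\xi|)u(\xi)\big).
\end{equation}

Under the hypothesis of the proposition, the function \eqref{u} belongs to $\Ag(X_B)$, by
Lemma \ref{M} (1) and Proposition \ref{geninv}. Then \eqref{lowformula}, \eqref{Tu} and
\eqref{defgamma} give $(1+\Gamma_V)(U_1\Phi(D)-T_u)=U\Phi(D)$.
\end{proof}

\section{Low energy estimate II, exceptional case}

\begin{proposition}\label{low2}
Let $m\geq5$ and let $H$ be of exceptional type. Let $\Phi\in C_0^\infty(O)$ be radial and equal to
$1$ near $0$, with $O$ as in Proposition \ref{excinv}. Then, for $1\leq p\leq\infty$, $W\Phi(D)$ is
bounded in $L^p$ if and only if $\Eg\subset L^{p'}$.
\end{proposition}

\begin{proof}
Take $U=1$ in \eqref{u}, so that $U_1=W_1$. By \eqref{stat} and \eqref{lowformula},
\[
W\Phi(D)=W_1\Phi(D)-\Op\big(G_1(|\xi|)u(\xi)\big).
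\]
We have $\la\phi_j,V_0W_1e_\xi\ra=-\la\psi_j,e_\xi\ra$, which is in $\Ag$ because $\psi_j\in L^1$. Put
\[
c(\xi)=-\Phi(\xi)N(|\xi|)^{-1},\qquad a_i(\xi)=\sum_jc_{ij}(\xi)\la\psi_j,e_\xi\ra\in\Ag .
\]
By Proposition \ref{excinv}, $u(\xi)-|\xi|^{-2}\sum_ia_i(\xi)g_i$ is a compactly supported element of
$\Ag(X_B)$. It follows from \eqref{Tu} and \eqref{G1} that
\begin{equation}\label{reduction}
W\Phi(D)+W_1S\in\Ug,\qquad S=\sum_i\Op\big(|\xi|^{-2}a_i(\xi)G_0(|\xi|)\psi_i\big).
\end{equation}
Since $W_1$ is an isomorphism of $L^p$, it suffices to decide when $S$ is bounded.

Let $\tilde\Phi\in C_0^\infty$ be equal to $1$ on $\supp\Phi$. Define $G^\flat$, $G^\sharp$, $F_1$ and $F_2$ as in
Lemma \ref{model}, with $\tilde\Phi$ in place of $\Phi$. Then
\[
G_0(\lam)\psi_i=\psi_i\ast G^\flat(\lam,\cdot)+G^\sharp(0)\psi_i+\lam^2q_i(\lam).
\]
Here $G^\sharp(0)\psi_i\in L^1\cap L^\infty$, and $q_i$ is an analytic function of $\lam^2$ with values in
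$L^1\cap L^\infty$, because convolution maps $(L^1\cap L^{m_\ast})\times(L^1\cap L^{m-1})$ into that space.
The operator $R_i=\Op(\tilde\Phi(\xi)q_i(|\xi|))$ has a kernel which is a rapidly decreasing function of
$y$ with values in $L^1_x\cap L^\infty_x$. So $R_i$ is bounded in every $L^p$.

Since $|\xi|^{-2}\la\psi_j,e_\xi\ra=(2\pi)^{m/2}\overline{\hat\varphi_j(\xi)}$, we have for any fixed
function $h$
\[
\Op\big(|\xi|^{-2}a_i(\xi)h\big)=h\otimes\zeta_i,\qquad\zeta_i=\sum_j\overline{c_{ij}}(D)\varphi_j .
\]
Using also $\psi_i\ast G^\flat(0,\cdot)+G^\sharp(0)\psi_i=\varphi_i$, we arrive at two expressions for $S$:
\begin{align}
S&=\sum_i\big(\psi_i\ast\Op(F_1)+R_i\big)a_i(D)+\sum_i\big(G^\sharp(0)\psi_i\big)\otimes\zeta_i,
\label{S1}\\
S&=\sum_i\big(\psi_i\ast\Op(F_2)+R_i\big)a_i(D)+\sum_i\varphi_i\otimes\zeta_i .\label{S2}
\end{align}
All their terms are bounded in $L^2$, because $\frac m{m-2}<2<\frac m2$. Thus both identities extend
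from $\Dg$ to $L^2$. The multipliers $a_i(D)$ and $\overline{c_{ij}}(D)$ are convolutions with $L^1$
functions.

Let $1\leq p<\frac m2$. Then $p'>\frac m{m-2}$, so $\Eg\subset L^{p'}$ and $\zeta_i\in L^{p'}$. By \eqref{S1}
and Lemma \ref{model}, $S$ is bounded in $L^p$.

Let $\frac m2\leq p\leq\infty$. By \eqref{S2} and Lemma \ref{model}, $S$ is bounded in $L^p$ if and only if
$\sum_i\varphi_i\otimes\zeta_i$ is. The $\varphi_i$ are linearly independent elements of $L^p$, so this
happens if and only if all $\zeta_i$ are in $L^{p'}$. If $\Eg\subset L^{p'}$, then
$\varphi_j=W_1^\ast\phi_j\in L^{p'}$, and hence $\zeta_i\in L^{p'}$.

Conversely, suppose that all $\zeta_i$ are in $L^{p'}$. Take $\Phi_0\in C_0^\infty$ equal to $1$ near $0$
and supported where $\Phi=1$. Then
\[
\Phi_0(D)\varphi_j=-\sum_i\big(\Phi_0\overline{N_{ji}(|\cdot|)}\big)(D)\,\zeta_i\in L^{p'} .
\]
Also $(1-\Phi_0(D))\varphi_j$ is the convolution of $\psi_j$ with an $L^1$ function, so it lies in
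$L^1\cap L^2\subset L^{p'}$. Therefore $\varphi_j\in L^{p'}$ and $\phi_j=W_1\varphi_j\in L^{p'}$.
\end{proof}

\section{High energy estimate}

In this section $H$ may be of either type. Fix a radial $\Phi\in C_0^\infty$ equal to $1$ near $0$,
and define $\Tg_n\in\Bb(\Ug)$ by $\Tg_nU=U(1-\Phi(D/n))$. These operators are uniformly bounded by
\eqref{average}, and they commute with $\Gamma_V$ by \eqref{commute}.

\begin{lemma}\label{small}
$\|\Tg_n\Gamma_V^2\|_{\Bb(\Ug)}\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
By density and Proposition \ref{gamma} we may assume that $V\in C_0^\infty$, with support in a ball
$B$. Since $\Phi(D/n)$ commutes with isometries, \eqref{gammaU}, \eqref{commute} and \eqref{average}
give
\[
\|\Tg_n\Gamma_V^2\|_{\Bb(\Ug)}\leq\sup_{\Pi\in\Pg}\|\Tg_n\Gamma_V\Omega[1_\Pi V]\|_\Ug .
\]
The set $\{\Omega[1_\Pi V]:\Pi\in\Pg\}$ is compact in $\Ug$. Indeed, the dependence on $\Pi$ is continuous,
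and $1_\Pi V$ is $0$ or $V$ unless $\pa\Pi$ meets $B$. By Lemma \ref{born}, it is therefore enough to
prove that $\Tg_n\Gamma_V\Omega[g]\to0$ in $\Ug$ for each $g\in\Dg$.

For such $g$, $L[g]$ is a Schwartz function of $t$, uniformly in $\w$. The substitution
$y=-2\rho\w$ in \eqref{omega} gives $V\Omega[g]=\int g_y\tau_y\,dy$, where
\[
g_y(x)=2^{-m}\rho^{1-m}V(x)L[g](x\cdot\w-\rho,\w).
\]
We have $\|g_y\|_X\leq C|y|^{1-m}\ay^{-2}$, so $y\mapsto g_y$ is in $L^1(\R^m,X_B)$. Testing on
$E(\lam)f$ and using \eqref{reflect}, we find
\[
\Gamma_V\Omega[g]=\int\Omega[g_y]\tau_y\,dy .
\]
Composition with $\Phi(D/n)$ on the right replaces $g_y$ by its convolution $g_y^{(n)}$, in the
variable $y$, with an approximate identity. Hence
\[
\|\Tg_n\Gamma_V\Omega[g]\|_\Ug\leq C\int\|g_y-g_y^{(n)}\|_X\,dy\to0 .\qedhere
\]
\end{proof}

\begin{proposition}\label{high}
If $n'$ is large enough, then $\Tg_{n'}U\in(1+\Gamma_V)\Ug$ for every $U\in\Ug$.
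\end{proposition}

\begin{proof}
Choose $n$ with $\|\Tg_n\Gamma_V^2\|<1$, and let $n'$ be so large that $\Tg_n\Tg_{n'}=\Tg_{n'}$. Then
$\Gamma_V^{2j}\Tg_{n'}=(\Tg_n\Gamma_V^2)^j\Tg_{n'}$. So the series $\sum_{j\geq0}(-\Gamma_V)^j\Tg_{n'}U$ converges in
$\Ug$, and $1+\Gamma_V$ maps its sum to $\Tg_{n'}U$.
\end{proof}

\section{Completion of the proof of Theorem \ref{main}}

{\it Part} (1). Let $H$ be of generic type. By Propositions \ref{low1} and \ref{high}, $1+\Gamma_V$ is
surjective. It is also injective, so it is invertible in $\Ug$. By \eqref{identify},
$W=(1+\Gamma_V)^{-1}1\in\Ug$, which is \eqref{structure}.

Suppose that $\pa^\alpha V\in\Vg$ for $|\alpha|\leq\ell$. Translations are isometries of $\Vg$, and they are
strongly continuous because $C_0^\infty$ is dense. Hence $y\mapsto\tau_yV\in\Vg$ is of class $C^\ell$. So is
\[
y\mapsto\tau_yW\tau_{-y}=(1+\Gamma_{\tau_yV})^{-1}1\in\Ug .
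\]
Let $U_\beta\in\Ug$ be its derivatives at $y=0$. Differentiating
$\tau_yWf=(\tau_yW\tau_{-y})\tau_yf$, we obtain
\[
\pa^\alpha Wf=\sum_{\beta\leq\alpha}\binom\alpha\beta U_\beta\,\pa^{\alpha-\beta}f,\qquad|\alpha|\leq\ell .
\]
This holds first for $f\in H^\ell$, and then for $f\in L^2\cap W^{|\alpha|,p}$ by mollification. The bounds
in $W^{k,p}$ follow.

\medskip\noindent
{\it Part} (2). Let $m\geq5$, so that $\Eg=\ker H$. If $\ker H=\{0\}$, we apply part (1). Otherwise
take $\Phi$ as in Proposition \ref{low2}. Propositions \ref{low1} and \ref{high}, with \eqref{identify}, give
$W(1-\Phi(D))\in\Ug$. Thus $W$ is bounded in $L^p$ if and only if $W\Phi(D)$ is, and Proposition
\ref{low2} gives the criterion. The last assertion of (2) is contained in Lemma \ref{kernel}.

\medskip\noindent
{\it Part} (3). As in \cite[Section 7]{FY}, we use the intertwining property. Multiplication by $V$ is
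bounded in $W^{k,p}$ for $k\leq\ell$, and $(H_0+a)^{-1}$ has norm $O(1/a)$ there. For large $a>0$, both $H+a$
and $H_0+a$ are therefore isomorphisms from $W^{k+2,p}$ onto $W^{k,p}$. The identity
$W=(H+a)^{-1}W(H_0+a)$ then carries a bound in $W^{k,p}$ to a bound in $W^{k+2,p}$. We start from
$k=0$, obtain $k=1$ by interpolation between $k=0$ and $k=2$, and continue by induction. This
completes the proof of Theorem \ref{main}.

\medskip
It remains to justify the claim about decay in Remark \ref{sharp}. Let
\[
V(x)=-\delta\,\ax^{-2}\big(\log(2+|x|^2)\big)^{-1}.
\]
This potential satisfies \eqref{ex1} with $\ep=0$ and belongs to $L^{m/2}$. For small $\delta>0$, (R1) shows
that $H$ is of generic type and has no eigenvalues, so $W$ is unitary. Suppose that $W$ were bounded in
both $L^1$ and $L^\infty$. Then \eqref{inter} would give $\|e^{-tH}f\|_\infty\leq C\|f\|_\infty$ for all $t>0$ and
$f\in L^2\cap L^\infty$. Since $V\leq0$, the Duhamel series gives, for $f\geq0$,
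\[
e^{-tH}f\geq\int_0^te^{-sH_0}|V|e^{-(t-s)H_0}f\,ds .
\]
Letting $f$ increase to $1$ and then $t\to\infty$, we would find that $|x|^{2-m}\ast|V|$ is bounded. But this
convolution is infinite everywhere, because $\int_2^\infty(r\log r)^{-1}dr=\infty$.

\end{document}
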